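# Irregular Virasoro blocks as tau functions: quantum Painlevé I, and the Kyiv formula in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rank 5/2 irregular Virasoro block satisfies the bilinear equations of quantum Painlevé I, with explicit coefficients and general central charge. At $c=1$ this proves the conjectured Painlevé I/CFT correspondence. We then prove that, for every integer or half-integer rank, the Fourier transform of the $c=1$ Gaiotto–Teschner–Nagoya block is an isomonodromic tau function.

## 1. Introduction

### 1.1 Previous results

The Kyiv formula [GIL] writes the Painlevé VI tau function as a Fourier series of $c=1$ conformal blocks; see [ILT, BS] for proofs. Similar expansions at $t=\infty$ for the other Painlevé equations were proposed in [BLMST]. Nagoya and Nakagawa [NN] proved those for Painlevé V and IV that are built from irregular *vertex operators*.

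Blocks built from the higher-rank irregular *vectors* of Gaiotto and Teschner [GT] had been matched with tau functions only to finite order. This was done in [NU] for ranks 2 and 3, and in [PP, IILZ] for rank 5/2. The vectors themselves were constructed in [IILZ] for rank 5/2 and by Nagoya [N1] for all ranks. The authors of [IILZ] conjecture the Painlevé I/CFT correspondence and write that "a rigorous proof, and even a heuristic derivation" remains open. They also ask for an extension to the Painlevé I hierarchy.

For $c\ne1$, Bonelli, Shchechkin and Tanzini [BST1, BST2] found the bilinear quantum Painlevé equations and compared solutions with irregular blocks to finite order. Nagoya [N2] derived the bilinear operators of quantum Painlevé V and IV from vertex operators, leaving the scalar coefficients undetermined.

Our new results are Theorem 1, Corollary 2 and Theorem 3. The blocks are formal series, and our results are identities of formal series. We make no claim about summability.

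### 1.2 Quantum Painlevé I

Let $\epsilon_1\epsilon_2\neq0$, $\hbar^2=-\epsilon_1\epsilon_2$ and $c=1-6(\epsilon_1+\epsilon_2)^2/\hbar^2$. Let $M_a$ be the rank 2 irregular Verma module, generated by $v$ with
$$\hbar^2(L_2,L_3,L_4)v=(a,0,\tfrac14)v,\qquad L_nv=0\quad(n>4).$$
The vacuum functional is defined by $\langle v\rangle=1$ and $\langle L_n\,\cdot\,\rangle=0$ for $n\le1$.

By [IILZ, N1] there is $I\in v+eM_a[[e]]$, unique up to a scalar series, such that
$$\hbar^2(L_3,L_4,L_5)I=(0,\tfrac14,e)I,\qquad L_nI=0\quad(n>5).\tag{1}$$
Its coefficients can be taken polynomial in $a$. The operator
$$\nabla=30e^3\partial_e-(L_2-2eL_1+6e^2L_0)$$
preserves the solutions of (1). We rescale $I$ by a formal scalar factor so that
$$\nabla I=\frac{I}{864\hbar^2e^2}.\tag{2}$$
The right side fixes the scalar gauge and is independent of $a$.

Put $\mathfrak q=-e^2$. The automorphism $L_n\mapsto(-1)^nL_n$ shows that $\langle L_2I\rangle/\langle I\rangle$ is even in $e$. So the *rank 5/2 block* can be normalized as
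$$Z(a\,|\,\epsilon_1,\epsilon_2)=\langle I\rangle=\exp\Big(-\frac1{103680\,\hbar^2\mathfrak q^2}+\frac a{60\,\hbar^2\mathfrak q}\Big)\,\mathfrak q^{\gamma}\Big(1+\sum_{k\ge1}E_k\mathfrak q^k\Big),\tag{3}$$
with $\gamma$ and the $E_k$ polynomial in $a$. We regard it as a function of
$$t=-\kappa^8/384,\qquad\text{where } e\kappa^5=4.$$

Define $D^k(F,F')=\partial_y^k\big[F(t+\epsilon_1y)F'(t+\epsilon_2y)\big]_{y=0}$. For $m\in\mathbb Z$ define
$$B_m(a)=\prod_{\substack{i,j\ge0,\ i+j\le|m|-2\\ i+j\equiv m\ (2)}}\Big(a+\operatorname{sgn}(m)\big((i+\tfrac12)\epsilon_1+(j+\tfrac12)\epsilon_2\big)\Big).$$

**Theorem 1.** *Let $a\in\mathbb C$ and $\epsilon_1\epsilon_2(\epsilon_1-\epsilon_2)\ne0$. For $\mu\in\{0,1\}$ and each $P\in\{D^1,\ D^3,\ D^4+\frac t8D^0\}$,*
$$\sum_{m\equiv\mu\ (2)}B_m(a)\,P\Big(Z(a+m\epsilon_1\,|\,2\epsilon_1,\epsilon_2-\epsilon_1),\ Z(a+m\epsilon_2\,|\,\epsilon_1-\epsilon_2,2\epsilon_2)\Big)=0.$$
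*Up to a common factor, the $m$-th term is $O(\mathfrak q^{\lfloor m^2/4\rfloor})$.*

These three operators make up the tau form of quantum Painlevé I [BST2, §1.2]. Write $\mathsf G$ for the Barnes function.

**Corollary 2 (Painlevé I/CFT correspondence).** *Let $Z(\nu)=Z(\nu\,|\,1,-1)$. Then*
$$\tau=\sum_{n\in\mathbb Z}\varrho^n\,\mathsf G(1+\nu+n)\,Z(\nu+n)$$
*satisfies $\tau\tau''''-4\tau'\tau'''+3\tau''^2+t\tau^2=0$. That is, $q=-(\log\tau)''$ solves $q''=6q^2+t$. No other family of the form (3), with $\hbar^2=1$ and $\gamma,E_k$ polynomial in $\nu$, has this property.*

Thus $Z$ is the Painlevé I series of [BLMST, IILZ]. Their variable $s$, with $s^4=24(-t)^5$, is given by $48is=1/\mathfrak q$.

### 1.3 Every rank at $c=1$

Let $R\in\frac12\mathbb Z$, $R\ge\frac32$, and $r=\lfloor R\rfloor$. Let $k$ run over the positive elements of $R+\mathbb Z$. Put $V(x)=\sum t_kx^k$, $\partial_k=\partial/\partial t_k$, and
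$$\mathcal J(x)=\tfrac12V'(x)+\frac\sigma x+\sum_kx^{-k-1}\partial_k,\qquad \mathcal T(x)=\sum_n\mathcal L_nx^{n-2}={:}\mathcal J(x)^2{:}\,.$$
For half-integer $R$, set $\sigma=0$ and add $1/(16x^2)$ to $\mathcal T$. The times $t_k$ with $k>R$ are auxiliary and are set to zero after differentiation.

A rank $R$ irregular vector satisfies
$$L_nI=\mathcal L_nI\qquad(n\ge0).\tag{4}$$
It has the form $(\text{scalar})\cdot(v+O(\Lambda))$, where $v$ generates an irregular Verma module of rank $\lceil R\rceil-1$. The parameters are as follows.

* For integer $R$, we have $\Lambda=t_R$, and $v$ has times $t_1,\dots,t_{R-1}$. In the notation of [N1], $kt_k=2ic_k$ and $\sigma=ic_0$.
* For half-integer $R$, the times of $v$ are the coefficients of a polynomial $U$ of degree $r$, with $U(0)=0$ and $V'^2/4=\Lambda x^{2r-1}+U'^2/4+O(x^{r-2})$. Here (4) is the system of [N1] in the twisted-boson gauge. A change of gauge multiplies all blocks by one function of $t$.

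Each such vector maps the module of its own rank to a completion of the next lower module. Compose these maps down to rank 1, writing $\sigma_j$ for the value of $\sigma$ in rank $j$. Then pair with a primary state of weight $\theta^2/4$. The result is the *block* $\mathcal B_\nu(t)$, where
$$\sigma_0=\theta/2,\qquad\nu_j=\sigma_{j+1}-\sigma_j\quad(0\le j<r).$$
Put $\mathbb J=\{0,\dots,r-1\}$. In the *vacuum case* we set $\theta=\nu_0=0$ and $\mathbb J=\{1,\dots,r-1\}$. The remaining parameters are generic.

**Theorem 3.** *Let $\mathcal Z_\nu$ be the explicit series (14) below.*

*(a) Its iterated expansion in the parameters $\Lambda$ of the successive ranks is $\mathcal B_\nu$, up to a constant factor.*

*(b) Let $\tau=\sum_n\varrho^n\mathcal Z_{\nu+n}$, summed over $n\in\mathbb Z^{\mathbb J}$, with $\sum n_j=0$ if $R$ is an integer. There is a $2\times2$ matrix $\Psi$, a formal series at $x=\infty$ with exponential factors $e^{\pm V/2}$ and constant nonzero determinant, such that*
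$$\partial_x\Psi=A\Psi,\qquad\partial_k\Psi=A_k\Psi.$$
*The matrices $xA$ and $A_k$ are polynomial in $x$, and so is $A$ in the vacuum case. Moreover*
$$(\Psi^{-1}\partial_x\Psi)_{11}=\frac{\mathcal J(x)\tau}\tau,\qquad-\det A=\frac{\mathcal T(x)\tau}{\tau}=\frac{\theta^2}{4x^2}+\sum_{n\ge1}\frac{\mathcal L_n\tau}{\tau}x^{n-2}.\tag{5}$$

The first identity in (5) is the Jimbo–Miwa–Ueno definition of the tau function. The special cases include:

| Rank | Second state | Equation |
|---|---|---|
| $3/2$ | primary | Painlevé II |
| $2$ | primary | Painlevé IV |
| $3$ | vacuum | Painlevé II |
| $g+3/2$ | vacuum | $g$-th member of the Painlevé I hierarchy |

**Methods.** Theorem 1 follows the strategy of [BS], a route suggested in [IILZ]. The new steps are a rank 5/2 Neveu–Schwarz vector and the exact evaluation of all coefficients.

Theorem 3 is proved independently. Its main step identifies the half-integer-rank vectors with the Witten–Kontsevich tau function. For integer rank, the use of screening and matrix integrals goes back to [GT, NR, BEH, GG]. Integrated soliton operators were used in two-dimensional gravity in [FY].

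## 2. Fock modules

Let $[J_m,J_n]=m\delta_{m+n,0}$, and let $L_n$ be the modes of $\frac12{:}J^2{:}+\lambda\partial J$. Consider $\mathbb C[J_{-1},J_{-2},\dots]v$ with $J_nv=y_nv$ for $n\ge0$. Assume $y_r\ne0$ for some $r\ge1$, and $y_n=0$ for $n>r$. Let $\Lambda_n$ be the eigenvalue of $L_n$ on $v$ for $n\geq r$, and put $\deg J_{-n}=n$.

For $n>0$, modulo terms of lower degree, $L_{r-n}$ acts as $y_rJ_{-n}$ and $L_{r+n}-\Lambda_{r+n}$ acts as $ny_r\,\partial/\partial J_{-n}$. This has two consequences.

**(F1)** The Fock module is the rank $r$ irregular Verma module.

**(F2)** Suppose $\Lambda_n(e)=\Lambda_n+O(e)$. A Laurent series solution of $L_nX=\Lambda_n(e)X$, $n>r$, has leading coefficient in $\mathbb Cv$. Hence the solutions form a space of dimension at most one over $\mathbb C((e))$.

The same holds for $\mathrm{Vir}\oplus\mathrm{Vir}$ acting on a tensor product of two such modules.

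## 3. Proof of Theorem 1

### 3.1 The time derivative as a Virasoro mode

Put
$$\hat L_n=\kappa^n\exp\big(\tfrac1{12e}\operatorname{ad}L_1\big)L_n.\tag{6}$$
These are the modes of $\sum L_nx^{n-2}dx^2$ in the coordinate $X$ given by $x=\kappa X-1/(12e)$. They act by finite sums on the module generated by $I$. From (1),
$$\hbar^2(\hat L_3,\hat L_4,\hat L_5)I=(2t,0,4)I,\qquad\hat L_2I=\kappa^2\Big(L_2+\frac1{864\hbar^2e^2}\Big)I.$$

Let $Y=L_0/5-L_1/(15e)$. Then $e\partial_e\hat L_n=[Y,\hat L_n]$, and (2) reads
$$(e\partial_e-Y)I=\tfrac12(e\partial_et)\,\hat L_2I.$$
Since $\langle Y\,\cdot\,\rangle=0$, induction on $k$ gives
$$\langle\hat L_2^kI\rangle=(2\partial_t)^kZ.\tag{7}$$

### 3.2 Two Virasoro algebras

We first assume $\epsilon_1\epsilon_2=-\frac14$, and remove this restriction at the end of §3.5. Put $\lambda=\epsilon_1+\epsilon_2$ and $d=\epsilon_1-\epsilon_2$.

Let $\psi,f$ be anticommuting free fermions with $\{\psi_k,\psi_l\}=\{f_k,f_l\}=\delta_{k+l,0}$ for $k,l\in\mathbb Z+\frac12$. The fields
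$$T^{NS}=\tfrac12{:}J^2{:}+\lambda\partial J+\tfrac12{:}\partial\psi\,\psi{:},\qquad G=J\psi+2\lambda\partial\psi$$
generate the Neveu–Schwarz algebra. In §§3.2–3.5, $L_n$ and $G_k$ denote their modes.

Let $\mathcal F$ be the $(J,\psi)$ Fock module with $J_0=2a+3\lambda$, $J_2v=v$, and $J_nv=0$ for all other $n>0$. Then $(L_2,L_3,L_4)v=(2a,0,\frac12)v$. The symbols of $L_{2-n}$ and $G_{2-k}$ are $J_{-n}$ and $\psi_{-k}$. So, as in (F1), $\mathcal F$ is the induced Neveu–Schwarz module.

Let $\mathcal H$ be the tensor product of $\mathcal F$ with the Fock module of $f$. With $T^f=\frac12{:}\partial f\,f{:}$, define for $l=1,2$
$$H=-ifG+4\lambda T^f,\qquad g_l=(1+4\epsilon_l^2)^{-1/2},\qquad T^{(l)}=g_l^2\,(T^{NS}+T^f+2\epsilon_lH).$$
The fields $T^{(1)},T^{(2)}$ generate commuting Virasoro algebras. This is the embedding of [BBFLT, BS] with $b=-2i\epsilon_1$. We have
$$T^{(1)}+T^{(2)}=T^{NS}+T^f,\qquad H=2\epsilon_1T^{(1)}+2\epsilon_2T^{(2)}.\tag{8}$$

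Put $\chi^\pm=(f\pm i\psi)/\sqrt2$ and $j={:}\chi^+\chi^-{:}$, and call $j_0$ the charge. Substitution gives
$$H=jJ+\lambda\partial j+\lambda{:}j^2{:}-2\lambda\chi^+\partial\chi^+.$$
In terms of the commuting normalized currents $J^{(l)}=g_l(J+2\epsilon_lj)$, it follows that
$$T^{(l)}=\tfrac12{:}(J^{(l)})^2{:}+\lambda g_l\partial J^{(l)}-4\lambda\epsilon_lg_l^2\,\chi^+\partial\chi^+.\tag{9}$$
The last term raises the charge by 2, and the others preserve it.

For $m\ge0$ put $|\pm m\rangle=\chi^\pm_{1/2-m}\cdots\chi^\pm_{-1/2}v$. This vector spans the lowest degree, $m^2/2$, in charge $\pm m$.

The mode $H_2$ equals $j_0$ plus an operator that lowers degree and does not lower charge. Hence $\mathcal H$ is the direct sum of the generalized eigenspaces $\mathcal H_m$ of $H_2$, for $m\in\mathbb Z$. They are $\mathrm{Vir}\oplus\mathrm{Vir}$-submodules, because $(\operatorname{ad}H_2)^kL^{(l)}_n$ is proportional to $L^{(l)}_{n+2k}$ and so kills any given vector for large $k$.

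The projection $\Pi_m$ onto $\mathcal H_m$ is locally a polynomial in $H_2$. It therefore preserves parity, does not raise degree, and does not lower charge. On the associated graded space of either filtration it is the projection to charge $m$.

Consequently $\mathcal H_m$ lies in charges $\ge m$, and taking the charge $m$ component identifies it with a Fock module for $J^{(1)},J^{(2)}$. By (9) and (F1),
$$\mathcal H_m\cong M_{a+m\epsilon_1}\otimes M_{a+m\epsilon_2},\qquad\text{with generator } w_m=\Pi_m|m\rangle.$$
The factors have $\hbar_l^2=1/(2g_l^2)$ and $c_l=1-6\lambda^2/\hbar_l^2$, as required in Theorem 1. This decomposition is also proved in [N2]. The vector $w_m$ has symbol $|m\rangle$, and $w_m=|m\rangle$ for $m\ge0$.

**Reflection.** The induced module $\mathcal F$, its filtration and its symbols do not change under $(\epsilon_1,\epsilon_2)\mapsto(-\epsilon_1,-\epsilon_2)$. The involution $f\mapsto-f$ sends $H_\lambda$ to $-H_{-\lambda}$. Comparing symbols, it sends $w_m(\lambda)$ to $(-1)^mw_{-m}(-\lambda)$. It fixes the vectors $I_\mu$ and the functional $\ell$ introduced below. So Lemmas 5 and 6 need only be proved for one sign of $m$.

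### 3.3 The Neveu–Schwarz vector of rank 5/2

**Lemma 4.** *For $\mu\in\{0,1\}$ there is $I_\mu=\psi_{-1/2}^\mu v+O(e)$ in $\mathcal F[[e]]$, of parity $\mu$, such that*
$$(L_3,L_4,L_5)I_\mu=(0,\tfrac12,2e)I_\mu,\qquad L_nI_\mu=G_kI_\mu=0\quad(n>5,\ k\ge\tfrac72).\tag{10}$$
*It is unique up to a scalar series. For $m\geq0$ of parity $\mu$, its coefficient of $\psi_{1/2-m}\cdots\psi_{-1/2}v$ has leading term $2^{\lfloor m/2\rfloor}e^{\lfloor m^2/2\rfloor}$.*

*Proof.* Uniqueness follows as in (F2).

For existence, define $y_n$ by $\sum_{n\ge2}y_nx^{n-1}=x\sqrt{1+4ex}$, and write
$$I_\mu=\exp\Big(\sum_{n\ge3}y_nJ_{-n}/n\Big)\tilde I.$$
The numbers $\frac12\sum_k y_ky_{n-k}$ are exactly the eigenvalues in (10). So (10) becomes a system $X_i\tilde I=0$ for $i=1,\frac32,2,\dots$, where $X_i$ comes from $L_{i+2}$ or $G_{i+2}$.

The leading term of $X_i$ is $\partial_i$, equal to $i\,\partial/\partial J_{-i}$ or $\partial/\partial\psi_{-i}$. Relative to $\partial_i$, every other term changes the pair (order in $e$, degree) by $(p,p)$ with $p\ge1$, or by $(0,-2)$.

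Define the weight as twice the order minus the degree. We solve by increasing weight, starting from $\psi^\mu_{-1/2}v$, as for Airy structures [KS]. Suppose the partial solution has leading errors $R_i$ of weight $w+i$. Only finitely many of them are nonzero. The supercommutator $[X_i,X_j\}$ is a multiple of $X_{i+j+2}$, so the part of weight $w+i+j$ gives
$$\partial_iR_j\mp\partial_jR_i=0.$$
The polynomial Poincaré lemma now supplies the term of weight $w$.

Every resulting term has degree $=\text{order}+\mu/2-2p$ for some integer $p\ge0$. Hence $\tilde I\in\mathcal F[[e]]$. The vectors $I_\mu$ and $\tilde I$ have the same purely fermionic coefficients, so the coefficient in the statement has order at least $\lfloor m^2/2\rfloor$. Write it as $P_m(4e)^{\lfloor m^2/2\rfloor}+\cdots$, with $P_0=P_1=1$.

The part of $\tilde I$ with $p=0$ is killed by $\sum_ny_n\psi_{k-n}$ for $k\ge\frac72$. By homogeneity set $4e=1$, and identify $\psi_k$ with $\xi^{-k-1/2}$. These annihilators become $\xi^{-n}\sqrt{1+\xi}$ for $n\ge2$. Write
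$$(\sqrt{1+\xi}-1)^{2m+2}=C(\xi)-\sqrt{1+\xi}\,\tilde C(\xi),$$
with polynomials satisfying $\deg C=m+1$, $\deg\tilde C=m$ and $C(0)=\tilde C(0)=2^{2m+1}$.

The annihilator $2^{-2m-1}\xi^{-m-2}\sqrt{1+\xi}\,\tilde C$ begins with $\xi^{-m-2}$. Its first term with a nonnegative power is $-2^{-4m-3}\xi^m$. Apply it and take the coefficient of $\psi_{-1/2-m}\cdots\psi_{-1/2}v$. This gives $P_{m+2}=2^{-4m-3}P_m$, which is the claim. ∎

**Lemma 5.** *For $m\equiv\mu\pmod 2$, the leading term of $\Pi_mI_\mu$ is $i^{-m}2^{-\mu/2}e^{\lfloor m^2/2\rfloor}w_m$.*

*Proof.* By (10), $H_nI_\mu=0$ for $n\ge3$. So $I_\mu$, and hence each $\Pi_mI_\mu$, satisfies (1) for both Virasoro algebras. By (F2), the leading term of $\Pi_mI_\mu$ is a multiple of $e^{k_m}w_m$ for some $k_m\le\infty$.

Take $m\le0$. Only the $\Pi_nI_\mu$ with $n\le m$ contribute to the $|m\rangle$-coefficient of $I_\mu$.

Suppose $k_m<\lfloor m^2/2\rfloor$ for some $m\leq 0$. Among such $m$, minimize first $k_m$ and then $m$. This is possible because each coefficient of $I_\mu$ has finitely many components. Then $k_n>k_m$ for all $n<m$. So the $|m\rangle$-coefficient of $I_\mu$ has order $k_m$, contradicting Lemma 4.

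Hence $k_m\ge\lfloor m^2/2\rfloor$ for all $m\le0$, and the required coefficient is that of $e^{\lfloor m^2/2\rfloor}|m\rangle$ in $I_\mu$. Since $\psi=i(\chi^--\chi^+)/\sqrt2$, Lemma 4 gives the stated value. ∎

### 3.4 The vacuum functional

By PBW there is a unique functional $\ell$ on $\mathcal H$ with $\ell(v)=\ell(G_{3/2}v)=1$ and
$$\ell L_n=0\ \ (n\le1),\qquad\ell G_k=0\ \ (k\le\tfrac12),\qquad\ell f_k=0\ \ (k<0).$$
It satisfies $\ell L^{(l)}_n=0$ for $n\le1$. So on $\mathcal H_m$ it equals $\beta_m\langle\cdot\rangle\otimes\langle\cdot\rangle$, where $\beta_m=\ell(w_m)$.

**Lemma 6.** *We have $\beta_m=B_m(a)$ for even $m$, and $\beta_m=i^mB_m(a)/\sqrt2$ for odd $m$.*

*Proof.* First consider a single rank 2 Fock module with $(y_0,y_1,y_2)=(\alpha,0,g)$ and background charge $\lambda'=\frac1{2\eta}-\eta$. We claim that
$$\Big\langle\exp\Big(\eta\sum_{k>0}\frac{J_{-k}z^k}k\Big)v\Big\rangle=\sum_{n\ge0}\frac{(A)_{2n}}{n!}\Big(\frac{-z^2}{4\eta g}\Big)^n,\qquad A=\eta(\alpha-2\lambda'),\tag{11}$$
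where $(A)_k$ is the rising factorial.

The vertex operator $\phi$ of charge $\eta$ has weight $h=(3\eta^2-1)/2$ and satisfies $\partial^2\phi=2\eta^2{:}T\phi{:}$. Let $v'$ be the generator with $y_0=\alpha-\eta$, and put $u(x)=x^{-2h}\langle\phi(1/x)v'\rangle$. Using $\langle L_n\,\cdot\,\rangle=0$ for $n\le1$, we obtain Weber's equation
$$u''=(\eta^2g^2x^2+\text{const})\,u.$$
Also, $u$ is $x^{-A}e^{-\eta gx^2/2}$ times the left side of (11) at $z=1/x$. The two-term recursion from Weber's equation proves (11).

Now let $m\ge0$. We have $\beta_0=1$, $\beta_1=i/\sqrt2$, and
$$0=\sqrt2\,\ell\big(f_{-m-3/2}|m+1\rangle\big)=\beta_{m+2}+\ell(X),\qquad X=\chi^-_{-m-3/2}|m+1\rangle.$$
The vector $X$ has charge $m$ and degree $(m+2)^2/2$. For $n\neq m$, the vector $\Pi_nX$ has smaller degree and lies in charges $\ge m+2$, so it vanishes. Thus $X\in\mathcal H_m$.

By bosonization, $X$ is the coefficient of $z^{2m+2}$ in $\exp(-\sum_{k>0} j_{-k}z^k/k)|m\rangle$. We have $-j=\sum_l\eta_lJ^{(l)}$ with $\eta_l=-2\epsilon_lg_l$, and $\lambda g_l=\frac1{2\eta_l}-\eta_l$. So (11) applies to both factors, with
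$$\eta_1g_1=-\eta_2g_2=-\frac1{2d},\qquad A_1=-\frac{a+\lambda/2+m\epsilon_1}d,\qquad A_2=-m-A_1.$$

Put $M=m+1$. Since $(A_1)_{2M-2n}(A_2)_{2n}=(A_1)_M(A_1+M-2n)_M$, we get
$$\frac{\ell(X)}{\beta_m}=\Big(\frac d2\Big)^M(A_1)_M\sum_{n=0}^M\frac{(-1)^n(A_1+M-2n)_M}{n!\,(M-n)!}=d^M(A_1)_M,$$
read with the denominator cleared if $\beta_m=0$. The sum equals $2^M$, being a normalized $M$-th difference, with step 2, of a monic polynomial of degree $M$. Therefore
$$\beta_{m+2}=(-1)^m\beta_m\prod_{i+j=m}\big(a+(i+\tfrac12)\epsilon_1+(j+\tfrac12)\epsilon_2\big).$$
The lemma follows by induction. ∎

### 3.5 The bilinear equations

Form $\nabla$ with the total Virasoro algebra $T^{NS}+T^f$. It preserves the solutions of (10). By uniqueness we can multiply $I_\mu$ by a scalar $\exp(\text{polar part in }e)\,\mathfrak q^{\gamma_\mu}(1+O(e))$ to get a vector $\mathbf I$ with
$$\nabla\mathbf I=\frac{\hbar_1^{-2}+\hbar_2^{-2}}{864e^2}\,\mathbf I.$$

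By (F2), $\Pi_m\mathbf I$ is a scalar multiple of the tensor product of the two normalized vectors of §1.2. Both satisfy this differential equation, so the scalar is constant. Lemma 5 then shows that the two exponents in (3) satisfy
$$\gamma^{(1)}+\gamma^{(2)}=\gamma_\mu+\lfloor m^2/4\rfloor.$$
Lemmas 5 and 6 together give
$$\ell(\Pi_mI_\mu)=2^{-\mu}B_m(a)\,\mathfrak q^{\lfloor m^2/4\rfloor}(1+O(e)),$$
which determines the constants.

Apply the change of coordinate (6) to all fields. By (7) and (8),
$$\ell(\hat H_2^k\,\mathbf I)=2^{-\mu}4^k\sum_{m\equiv\mu}B_m(a)\,D^k(Z^{(1)}_m,Z^{(2)}_m),\tag{12}$$
where $Z^{(l)}_m$ are the two blocks in Theorem 1. Only finitely many modes act, and $\sum_m\Pi_m\mathbf I$ converges $e$-adically, so termwise evaluation is valid.

We now compute the left side of (12) directly, dropping the hats. The new modes satisfy the same commutation relations, and the same annihilation conditions on $\ell$ and $\mathbf I$. The eigenvalues become $(L_3,L_4,L_5)\mathbf I=(4t,0,8)\mathbf I$.

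Put $K=iH_2$. Then
$$[K,f_k]=-G_{k+2}-4i\lambda(k+1)f_{k+2}.$$
On vectors killed by all $f_k$ with $k>0$, the operator $K$ acts as $\sum_{k\ge5/2}f_{2-k}G_k$. Using $\{G_k,G_l\}=2L_{k+l}$ for $k+l>0$, we find
$$K\mathbf I=f_{-1/2}G_{5/2}\mathbf I,\qquad K^2\mathbf I=-G_{3/2}G_{5/2}\mathbf I,$$
$$K^3\mathbf I=8f_{-1/2}G_{3/2}\mathbf I-16f_{-3/2}G_{5/2}\mathbf I.$$
Hence $\ell(K\mathbf I)=\ell(K^3\mathbf I)=0$, and
$$\ell(K^4\mathbf I)=-8\,\ell(G_{3/2}^2\mathbf I)+16\,\ell(G_{1/2}G_{5/2}\mathbf I)=-32t\,\ell(\mathbf I).$$
With (12), these are the three equations of Theorem 1.

Finally, rescale $(a,\epsilon_l,e)\mapsto(wa,w\epsilon_l,w^{-1/2}e)$ and use the grading automorphism of the Virasoro algebra. This multiplies $Z$ by $w^{-\gamma}$, $B_m$ by $w^{\lfloor m^2/4\rfloor}$, and both $t$ and $D^4$ by $w^{4/5}$. The equations are preserved, so the restriction $\epsilon_1\epsilon_2=-\frac14$ can be removed. ∎

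### 3.6 Proof of Corollary 2

Take $\epsilon_1=-\epsilon_2=\frac12$. Then $2D$ is the ordinary Hirota derivative, and
$$\mathsf G(1+a+\tfrac m2)\,\mathsf G(1+a-\tfrac m2)=B_m(a)\,\mathsf G(1+a+\tfrac\mu2)\,\mathsf G(1+a-\tfrac\mu2).$$
So the coefficient of $\varrho^N$ in the equation for $\tau$ is the last equation of Theorem 1, with $a=\nu+N/2$ and $\mu\equiv N$.

For uniqueness put $\nu=0$, so that only $n\ge0$ occur. Then $q_0=-(\log Z(0))''$ is the unique formal power series solution of Painlevé I with its given leading term. This determines $Z(0)$.

For $N\geq 1$, the coefficient of $\varrho^N$ expresses $u''-12q_0u$, where $u=(Z(N)/Z(0))''$, through $Z(0),\dots,Z(N-1)$. The homogeneous equation has one formal solution, up to scale, for each exponential factor $\exp(\pm1/(60\mathfrak q))$, and none for any other factor. Thus $Z(1)$ is fixed by its normalization, and $Z(N)$ is fixed for $N\ge2$. Polynomiality in $\nu$ finishes the proof. ∎

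## 4. Proof of Theorem 3

### 4.1 Background correlators

Let $\mathcal V_q(x)$ be the operator $e^{qV(x)}\exp(-2q\sum_kx^{-k}\partial_k/k)$, with one extra factor:

* for integer $R$, multiply by $x^{2q\sigma}$ and then raise $\sigma$ by $q$;
* for half-integer $R$, multiply by $(4x)^{-q^2}$.

In both cases
$$[\mathcal L_n,\mathcal V_q(x)]=\big(x^{1-n}\partial_x+(1-n)q^2x^{-n}\big)\mathcal V_q(x).$$

For integer $R$ let $\tau^\circ=1$, with $\sigma=0$. For half-integer $R$ let $\tau^\circ=\exp\sum_gF_g$ be the Witten–Kontsevich series, with the dilaton shift absorbed in $t_{3/2}$. We use these standard facts about it [K, DVV].

* It is a KdV tau function in the times $T_{2k}=t_k/2$.
* $F_g$ is a power series in $t_{1/2}$ over $\mathbb C[t_{3/2}^{\pm1},t_{5/2},\dots]$. It has degree $2-2g$ in $t$, and weight zero when $t_k$ has weight $k$. The one exception is the term $-\frac1{24}\log t_{3/2}$ in $F_1$.
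* $F_0=O(t_{1/2}^3)$.

In both cases $\mathcal L_n\tau^\circ=0$ for $n\le1$.

Put $\Omega=\prod_i\mathcal V_{q_i}(x_i)\,\tau^\circ$. For integer $R$,
$$\Omega=\prod_{i<j}(x_i-x_j)^{2q_iq_j}\prod_ie^{q_iS(x_i)},\qquad S=V.$$

For half-integer $R$, put $\zeta=\sqrt{x-b}$ and write $V=S+O(\zeta^{-1})$ with $S=\sum_{k>0}s_k\zeta^{2k}$. Choose $b=b(t)$ so that $s_{1/2}=0$ and $s_{3/2}\ne0$. The first-order operator $\mathcal L_1$ translates the $x_i$, and $e^{b\mathcal L_1}F(t)=e^{Q(t,b)}F(s)$ with $Q$ quadratic in $t$. Hence
$$\Omega=e^Q\prod_{i<j}(x_i-x_j)^{2q_iq_j}\prod_{i,j}(\zeta_i+\zeta_j)^{-2q_iq_j}\prod_ie^{q_iS(x_i)}\;\tau^\circ\Big(s_k-\frac2k\sum_iq_i\zeta_i^{-2k}\Big).\tag{13}$$

We expand in decreasing homogeneous degree in $t$. The logarithm of the last factor is $-\frac1{24}\log s_{3/2}$ plus terms of negative degree. Each such term is a polynomial in $s_{3/2}^{-1}$, the $s_k$ and the sums $\sum_iq_i\zeta_i^{-2k}$.

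So (13) defines $\Omega$ for every such $b$ and all distinct $x_i\ne b$. The linear and bilinear differential identities used below persist under this continuation. Indeed, after common prefactors are removed, they are identities of rational functions of $s,b,\zeta_i$ in each degree.

### 4.2 The series $\mathcal Z_\nu$

For generic $t$, the function $S'$ has $r-1$ simple nonzero zeros $\xi_1,\dots,\xi_{r-1}$, not counting the branch point $b$. Put $\xi_0=0$.

For $N\in\mathbb Z_{\ge0}^{\mathbb J}$, take $\Omega$ with charge $\theta/2$ at $0$ and $\sum N_j$ charges equal to $1$. Define
$$\mathcal Z_N=\frac1{\prod_j N_j!}\int\Omega\,\prod_i dx_i,$$
where $N_j$ variables are integrated formally near $\xi_j$. This means that we keep the factor $x^\theta e^{S'(0)x}$ at the endpoint $0$, and the Gaussian factor at each saddle. We expand everything else in Taylor series and integrate termwise.

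Formal integration obeys Fubini's theorem and commutes with differentiation in parameters. It kills total derivatives; at the endpoint, these are derivatives of $x^{\theta+1}$ times a regular function.

The Laguerre and Gaussian integrals give
$$\begin{aligned}\mathcal Z_N={}&\frac{\mathsf G(1+N_0)\,\mathsf G(1+\theta+N_0)}{\mathsf G(1+\theta)\,(-S'(0))^{N_0(N_0+\theta)}}\prod_{j\ge1}\frac{(2\pi)^{N_j/2}\,\mathsf G(1+N_j)}{(-S''(\xi_j))^{N_j^2/2}}\\&\times\mathcal E\prod_{i<j}(\xi_j-\xi_i)^{2\bar N_i\bar N_j}\prod_je^{\bar N_jS(\xi_j)}\Big(1+\sum_{d\ge1}z_d(N;t)\Big).\end{aligned}\tag{14}$$
Here $\bar N_j=N_j+\delta_{j0}\theta/2$, and $z_d$ has degree $-d$ in $t$. For integer $R$ we have $\mathcal E=1$. For half-integer $R$,
$$\mathcal E=e^Qs_{3/2}^{-1/24}\prod_{i,j}\big(\zeta(\xi_i)+\zeta(\xi_j)\big)^{-2\bar N_i\bar N_j}.$$

Each $z_d$ is a polynomial in $N$. Indeed, in each degree the expanded integrand is polynomial in $N$ and the local power sums $\sum(x_i-\xi_j)^k$. The joint moments of power sums in the Gaussian and Laguerre unitary ensembles are polynomial in the matrix size. We define $\mathcal Z_\nu$ for complex $\nu$ by (14).

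Formula (14) shows that
$$\varrho^n\mathcal Z_{\nu+n}/\mathcal Z_\nu=X^n\times\Big(\text{a series of degree}\le-n_0^2-\tfrac12\sum_{j\ge1}n_j^2\Big).\tag{15}$$
The symbols $X_j$ collect the exponential and power factors whose exponents are linear in $n$. The coefficients of the series are rational in $\nu$.

We work in the differential ring of series of decreasing degree whose coefficients are Laurent polynomials in the $X_j$. The derivations $\partial_k$ do not raise degree, and $\tau/\mathcal Z_\nu=1+\cdots$ is invertible.

For $n\le0$, commute $\mathcal L_n$ through the vertex operators. The unit charges contribute total derivatives. Polynomial interpolation from integer $\nu$ then gives
$$\mathcal L_n\mathcal Z_\nu=0\quad(n<0),\qquad\mathcal L_0\mathcal Z_\nu=\tfrac{\theta^2}4\mathcal Z_\nu.\tag{16}$$
In the vacuum case we also get $\mathcal L_1\mathcal Z_\nu=0$.

### 4.3 Proof of part (b)

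For integer $R$, let $\tau_l$ be the Fourier sum over $\sum n_j=l$. For half-integer $R$, let $\tau_l=\tau$ for all $l$. Define row vectors
$$w_l(x;t)=\big(\mathcal V_{1/2}(x)\tau_l,\ \mathcal V_{-1/2}(x)\tau_{l+1}\big).$$

**Lemma 7.** *Every Taylor coefficient in $t-\tilde t$ of $\det\big(w_l(x;t);\,w_{l'}(x;\tilde t)\big)$ is a polynomial in $x$.*

*Proof.* Fix unit charges at $x_1,\dots,x_p$. For a subset $E$ of them, let $\Omega_E$ be the correlator containing those charges and the charge $\theta/2$. Consider
$$\sum_E\big[\mathcal V_{1/2}\Omega_E(t)\cdot\mathcal V_{-1/2}\Omega_{E^c}(\tilde t)-\mathcal V_{-1/2}\Omega_E(t)\cdot\mathcal V_{1/2}\Omega_{E^c}(\tilde t)\big].\tag{17}$$
In the integer case, restrict the first product to a fixed size $|E|=p_0$ and the second to $|E|=p_0+1$. We claim that (17) has polynomial Taylor coefficients.

In the integer case, $\mathcal V_{\pm1/2}$ multiplies $\Omega_E$ by $\big(x^{\theta/2}e^{V/2}\prod_{i\in E}(x-x_i)\big)^{\pm1}$. Both sums therefore have the same residue at $x_i$, namely
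$$x_i^\theta\,e^{(V+\tilde V)(x_i)/2}\prod_{j\ne i}(x_i-x_j)\sum_{E\sqcup E'=\{i\}^c,\ |E|=p_0}\Omega_E(t)\,\Omega_{E'}(\tilde t).$$
So (17) has no poles.

In the half-integer case, polynomiality of the determinant is the KdV bilinear identity. The operator $\mathcal V_{\theta/2}$ preserves KdV tau functions, since it translates the times and multiplies by the exponential of a linear form. The soliton operators $1+\alpha_i\mathcal V_1(x_i)$ preserve them too [DJKM]. The coefficient of $\alpha_1\cdots\alpha_p$ in the resulting bilinear identity is the claim.

Now integrate (17), with $M_j$ of the variables near $\xi_j$. We obtain the same statement for the sum over pairs $(\mathcal Z_N,\mathcal Z_{N'})$ with $N+N'=M$.

In the determinant of the lemma, fix a power $\varrho^m$, a Taylor coefficient and a negative power of $x$. Divide by $X^m\mathcal Z_\nu^2$. By (15), each degree receives contributions from finitely many $n$, with a bound independent of $\nu$. So each degree is a rational function of $\nu$. It vanishes when all $\nu_j$ are large integers, by the case $M=2\nu+m$. Hence it vanishes identically. ∎

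For integer $R$, let $\Psi$ have rows $w_0/\tau$ and $w_{-1}/\tau$. For half-integer $R$, let it have rows $w_0/\tau$ and $\partial_{1/2}(w_0/\tau)$.

By Lemma 7, $\det\Psi$ is a polynomial. Its leading term at infinity is $1$ or $-\frac12$ respectively, so it is constant. By Cramer's rule and Lemma 7, $A_k=\partial_k\Psi\,\Psi^{-1}$ is polynomial.

Equation (16) gives
$$x\partial_xw_l=\big(\mathcal L_0-\tfrac{\theta^2}4-\tfrac14\big)w_l.$$
The right side applies one $x$-independent differential operator in $t$ to both entries; in the integer case both entries have charge $\sigma+l+\frac12$. So Lemma 7 also shows that $xA$ is polynomial. In the vacuum case $\partial_xw_l=\mathcal L_1w_l$, so $A$ itself is polynomial.

It remains to prove (5). Lemma 7 implies the Fay identity
$$\big(\Psi(y)^{-1}\Psi(x)\big)_{11}=k(x,y)\;\tau^{-1}\,{:}\exp\Big(\int_y^x\mathcal J\Big){:}\,\tau.\tag{18}$$

* For half-integer $R$, $k=(\sqrt x+\sqrt y)/(2(xy)^{1/4})$, and (18) is the differential Fay identity for KdV tau functions [AvM].
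* For integer $R$, $k=1$. To derive (18), use Lemma 7 in a variable $z$, with $(l,l')=(0,-1)$ and $\tilde t_k=t_k-(x^{-k}-y^{-k})/k$. Multiply by $((1-z/x)(1-z/y))^{-1/2}$ and take the coefficient of $z^{-1}$.

Exchanging $x$ and $y$ gives the $(2,2)$ entry. The term of order $x-y$ in (18) is the first identity in (5). The term of order $(x-y)^2$ in the trace is $\frac12\operatorname{tr}A^2=\tau^{-1}\mathcal T\tau$, where $k$ supplies the term $1/(16x^2)$. Since $A$ is traceless, this and (16) give the second identity. ∎

### 4.4 Proof of part (a)

For $U=\sum u_kx^k$ write $U(p)=\sum u_kp_k$. By (F1), the rank $j$ module is
$$F_j=\mathbb C[p_1,p_2,\dots]\,e^{U(p)},\qquad\deg U=j,\quad p_0=\sigma_j.$$
The action is
$$\sum_nL_nx^{n-2}={:}\mathsf J(x)^2{:},\qquad\mathsf J(x)=\sum_{k\ge0}p_kx^{-k-1}+\frac12\sum_{k\ge1}kx^{k-1}\frac\partial{\partial p_k}.$$
The generator $e^{U(p)}$ satisfies (4).

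A solution of (4) of the form $(\text{scalar})\cdot(v+O(\Lambda))$ is unique up to a constant. This follows from (F2), because the vector fields in (4) span the tangent space. It therefore suffices to exhibit such solutions and compose them.

**Step 1: the half-integer vector.** For $|x_i|<|b|$, formula (13) has the form
$$\Omega=\prod_{i<j}(x_i-x_j)^{2q_iq_j}\;\mathcal I(t;p),\qquad p_k=\sum_iq_ix_i^k.$$
We claim that $\mathcal I$ is the irregular vector of rank $r+\frac12$.

To prove (4), add charges $\eta$ and $-\eta$ at $x'$ and $x$, and remove the factor $(x'-x)^{-2\eta^2}$. Let $\Theta(x)$ be the coefficient of $2\eta^2(x'-x)^2$. By (13), $\Theta/\Omega$ is rational in $\sqrt{x-b}$ in each degree. At infinity, $\Theta$ has the expansion
$$\mathcal T(x)\Omega=\Big[\sum_{n\ge2}x^{n-2}\mathcal L_n+\sum_i\Big(\frac{q_i^2}{(x-x_i)^2}+\frac{\partial_{x_i}}{x-x_i}\Big)\Big]\Omega,$$
because $\mathcal L_n\tau^\circ=0$ for $n\le1$. So $\Theta$ equals this rational function of $x$. In particular, it is regular at $b$.

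In the annulus $|x_i|<|x|<|b|$, adding the two charges acts on $\mathcal I$ as ${:}\exp(2\eta\int_x^{x'}\mathsf J){:}$. So the Laurent expansion of $\Theta$ there is given by $\sum x^{n-2}L_n\mathcal I$. There is no pole between the annulus and infinity, so the two expansions agree. This holds for all configurations of charges, and hence $L_n\mathcal I=\mathcal L_n\mathcal I$ identically in $p$.

We now check the form of the expansion. Put $\delta=-1/b$ and write $S'=2m(x)\sqrt{1+\delta x}$, where $m$ is a polynomial of degree $r-1$. Then
$$(1+\delta x)\,m^2=\Lambda x^{2r-1}+U'^2/4+O(x^{r-2}).$$
By the implicit function theorem there is a branch on which $m=U'/2+O(\Lambda)$ and $\delta$ is $\Lambda$ times a unit. On this branch:

* $S(x)-S(0)=U(x)+O(\Lambda)$;
* $\zeta_i+\zeta_j=2\delta^{-1/2}(1+O(\Lambda))$;
* $s_k\delta^{-k}=O(\delta^{-r})$, with exactly this order for $k=\frac32$.

By the last point and weight homogeneity, the term of degree $-d$ in the logarithm of the last factor of (13) is $O(\delta^{rd})$. Each coefficient in $\Lambda$ of these expansions is polynomial in the $x_i$. Hence
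$$\mathcal I=e^Qs_{3/2}^{-1/24}(\delta/4)^{p_0^2}e^{p_0S(0)}\cdot e^{U(p)}\big(1+O(\Lambda)\big),$$
with coefficients polynomial in $p_0,p_1,\dots$. This proves the claim.

**Step 2: the integer vectors.** The screening current
$$(W(w)f)(p)=w^{2p_0}\exp\Big(-2\sum_{k>0}\frac{p_k}{kw^k}\Big)\,f\big((p_k+w^k)_{k\ge0}\big)$$
commutes with the Virasoro algebra up to total derivatives. For $f\in F_{j+1}$, with potential $V$ of degree $j+1$, put
$$\Phi f=\frac1{N_j!}\int W(w_1)\cdots W(w_{N_j})f\;dw.$$
The integral is taken at the saddle that tends to infinity as $\Lambda=t_{j+1}\to0$. Then $\Phi$ is a module map, and $\Phi e^{V(p)}$ satisfies (4).

Substitute $w=\omega/\Lambda$. The potential becomes $\Lambda^{-j}(\omega^{j+1}+t_j\omega^j+O(\Lambda))$, and each $p_kw^{-k}$ is $O(\Lambda^k)$. So $\Phi e^{V(p)}$ has the required form. It is therefore the rank $j+1$ vector with $\nu_j=N_j$.

**Step 3: composition.** Let $\nu=N$ be integral. Define a functional on $F_j$ by
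$$\ell_j(f)=\frac1{N_0!\cdots N_{j-1}!}\int\prod_{i<k}(x_i-x_k)^2\prod_ix_i^\theta\;f(p(x))\,dx,$$
with $N_0,\dots,N_{j-1}$ variables at the endpoint and the saddles.

Integration by parts gives $\ell_1L_n=0$ for $n<0$ and $\ell_1L_0=\frac{\theta^2}4\ell_1$. By PBW, $\ell_1$ is the pairing with the primary state.

In $\ell_{j+1}$, perform the $N_j$ outermost integrations first. The other saddles remain nondegenerate at $t_{j+1}=0$. So Taylor expansion in $t_{j+1}$ commutes with the remaining integrations, and the expansion of $\ell_{j+1}$ is $\ell_j\circ\Phi$.

For integer $R$ we have $\mathcal Z_N=\ell_r(e^{V(p)})$. For half-integer $R$, the same argument shows that the expansion of $\mathcal Z_N$ in $\Lambda$ is $\ell_r(\mathcal I)$. This proves (a) for nonnegative integral $\nu$.

**Step 4: interpolation.** As in (14), each integral above is an explicit prefactor times a series with coefficients polynomial in $N$. After the prefactors are cancelled, the equations (4) and the identities of Step 3 are polynomial in $N$, coefficient by coefficient. They therefore hold for complex $\nu$. By uniqueness, the interpolated vectors are those of [N1]. This proves (a). ∎

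**Remark.** For $R=\frac52$ in the vacuum case, Theorem 3 gives an independent derivation of the Fourier series in Corollary 2. As a check, the one-fold integral $\mathcal Z_1$ has first correction $-111i/(96s)$. This agrees with the known coefficient $-i\nu(94\nu^2+17)/96$ of [BLMST] at $\nu=1$.
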